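\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\tbl}{t_{\mathrm{bl}}}
\newcommand{\tret}{t_{\mathrm{cov}}^{\circlearrowright}}

\begin{document}

\title{\bf Cover times and blanket times without reversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ding, Lee, and Peres proved that the cover time and the blanket times of a reversible Markov chain all have the order of $\gamma_2(V,\sqrt\kappa)^2$, where $\kappa$ is the commute time and $\gamma_2$ is Talagrand's functional. We extend their theorem to all finite irreducible chains. For continuous-time blanket times it holds unchanged. For cover times it holds up to a factor $\log\omega$, where $\omega$ is the size of the largest set whose hitting times resemble those of a directed cycle. Reversible chains have $\omega\le4$, and in every chain the factor $\log\omega$ is attained on some subset of the states.

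The proof uses no isomorphism theorem. It also gives exponential concentration of cover times for non-reversible chains, and it proves the conjecture of Eisenbaum and Kaspi (2007) that continuity of the local times of a non-symmetric Markov process implies the majorizing measure condition.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Let $\{X_t\}$ be an irreducible continuous-time Markov chain on a finite set $V$, $|V|\ge2$, with generator $Q$ and stationary distribution $\pi$. We do not assume that it is reversible. If $T_x$ is the hitting time of $x$ and $\tau_{\mathrm{cov}}=\max_xT_x$, then the {\em cover time} is
\[
\tcov=\max_{z\in V}\E_z\tau_{\mathrm{cov}}.
\]
Put $H(x,y)=\E_xT_y$ and $\thit=\max_{x,y}H(x,y)$. The {\em commute time} $\kappa(x,y)=H(x,y)+H(y,x)$ is a metric on $V$. A discrete-time chain $P$, such as the random walk on a strongly connected directed graph, is included by taking $Q=P-I$, which changes none of these expectations.

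Every such chain has an associated centered Gaussian process $\{\eta_x\}_{x\in V}$ with $\E(\eta_x-\eta_y)^2=\kappa(x,y)$; see Section~\ref{sec:geometry}. For a reversible chain it is a multiple of the Gaussian free field. In that case, Ding, Lee, and Peres \cite{DLP} showed that $(\E\max_x\eta_x)^2$ determines the cover time and the blanket times up to constants. We study the same question for general chains.

\medskip\noindent{\bf The blanket time.}
The {\em local time} at $x$ is $L^x_t=\pi(x)^{-1}\int_0^t\1_{\{X_s=x\}}\,ds$. For $0<\delta<1$, let
\[
\tau^\circ(\delta)=\inf\{t>0:\min_xL_t^x\ge\delta t\},\qquad
\tau^\star(\delta)=\inf\{t>0:\min_xL_t^x\ge\delta\max_xL^x_t\}.
\]
Maximizing their means over the starting state gives the {\em weak} and {\em strong blanket times} $\tbl^\circ(\delta)$ and $\tbl^\star(\delta)$. Since $\sum_x\pi(x)L_t^x=t$, we have $\tcov\le\tbl^\circ(\delta)\le\tbl^\star(\delta)$. Throughout, $\lesssim$ and $\asymp$ hide universal constants, and a subscript names a parameter on which the constants may depend.

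\begin{theorem}\label{thm:blanket}
For every finite irreducible continuous-time chain and every $0<\delta<1$,
\[
\tbl^\circ(\delta)\asymp_\delta\tbl^\star(\delta)\asymp_\delta\Big(\E\max_{x\in V}\eta_x\Big)^2.
\]
\end{theorem}

\noindent{\bf Majorizing measures.}
For a finite metric space $(T,d)$, let
\[
\gamma_2(T,d)=\inf\max_{x\in T}\sum_{k\ge0}2^{k/2}\diam_d(A_k(x)).
\]
The infimum runs over sequences of successively finer partitions $A_k$ with $|A_0|=1$ and $|A_k|\le2^{2^k}$, and $A_k(x)$ is the cell containing $x$. For $B\subseteq V$ we abbreviate
\[
\Gamma(B)=\gamma_2(B,\sqrt\kappa),\qquad\Gamma=\Gamma(V).
\]
Talagrand's majorizing measures theorem \cite{T87} states that $\Gamma(B)\asymp\E\max_{x\in B}\eta_x$.

\medskip\noindent{\bf Cover times and circuits.}
The relation $\tcov\asymp\Gamma^2$ cannot hold for all chains. On the directed $n$-cycle with unit rates, any two states have commute time $n$. Thus $\Gamma^2\asymp n\log n$, whereas $\tcov=n-1$. We show that sets resembling this example are the only obstruction.

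Call a set of $k\ge2$ states a {\em circuit} if it has an ordering $x_1,\dots,x_k$ such that, with $x_{k+1}=x_1$,
\begin{equation}\label{eq:circuit}
\sum_{i=1}^kH(x_i,x_{i+1})\le2\min_{1\le i<j\le k}\kappa(x_i,x_j).
\end{equation}
In words, a tour of the entire set costs at most twice as much as a round trip between any two of its points. Let $\omega$ be the largest size of a circuit. Every pair is a circuit, so $\omega\ge2$. For a reversible chain, the cycle identity for hitting times \cite[Ch.~3]{AF} shows that the left side of \eqref{eq:circuit} equals $\frac12\sum_i\kappa(x_i,x_{i+1})$. Hence
\[
\omega\le4\quad\text{for every reversible chain.}
\]
Write $\tret(B)$ for the expected time to visit all of $B$ and return to the starting state, maximized over starting states in $B$.

\begin{theorem}\label{thm:cover}
For every finite irreducible chain,
\[
\frac{\Gamma^2}{\log\omega}\lesssim\tcov\lesssim\Gamma^2
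\qquad\text{and}\qquad
\max_{B\subseteq V,\ |B|\ge2}\frac{\Gamma(B)^2}{\tret(B)}\asymp\log\omega .
\]
\end{theorem}

There are several consequences. By \cite[Thm.~1.5]{DLP}, $\gamma_2$ can be approximated within a constant factor in deterministic polynomial time. So for fixed $\delta$ the same is true of the blanket times of an arbitrary chain.

Next, let $\En(f)=-\langle f,Qf\rangle_\pi$. The {\em sector condition} with constant $\Lambda\ge1$ asks that $|\langle f,Qg\rangle_\pi|\le\Lambda\sqrt{\En(f)\En(g)}$ for all $f,g$. It holds, for example, for the walk on a digraph whose arcs can be partitioned into directed cycles of bounded length. Let $\tcov^s$ be the cover time of the reversible chain with generator $(Q+Q^*)/2$, the adjoint being taken in $L^2(\pi)$.

\begin{theorem}\label{thm:sector}
Under the sector condition, $\tcov\asymp_\Lambda\Gamma^2\asymp_\Lambda\tcov^s$.
\end{theorem}

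One of our tools extends the concentration of reversible cover times, due to Zhai \cite{Zhai}, to all chains.

\begin{theorem}\label{thm:conc}
There is a universal $C$ such that for every finite irreducible chain, $z\in V$, and $\lambda\ge1$,
\[
\P_z\Big(|\tau_{\mathrm{cov}}-\tcov|\ge C\big(\sqrt{\lambda\,\thit\,\tcov}+\lambda\,\thit\big)\Big)\le2e^{-\lambda}.
\]
\end{theorem}

Finally, our bounds do not depend on $|V|$, so they pass to general state spaces. Eisenbaum and Kaspi \cite{EK} consider a recurrent Borel right process with a Borel right dual, whose points communicate and are regular for themselves. Its local times are normalized with respect to the invariant measure. They show that $d(x,y)=(\E_xL^x_{T_y})^{1/2}$ is the canonical metric of a centered Gaussian process $\eta$, and that continuity of $\eta$ (equivalently, the majorizing measure condition) implies joint continuity of the local times. They conjecture the converse \cite[Rem.~1.4]{EK}, which is the ``only if'' part of the next theorem.

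\begin{theorem}\label{thm:EK}
In this setting, the local times have a jointly $d$-continuous version if and only if $\eta$ has a continuous version on every $d$-compact set.
\end{theorem}

\subsection{Related work}

Winkler and Zuckerman \cite{WZ} introduced blanket times and conjectured that on graphs they have the order of the cover time. Building on Matthews' method \cite{Matthews}, Kahn, Kim, Lov\'asz, and Vu \cite{KKLV} proved this up to a factor $O((\log\log|V|)^2)$, and \cite{DLP} settled it. When $\thit=o(\tcov)$, the leading constant in the Gaussian formula was identified by Ding \cite{Ding} for trees and bounded-degree graphs. Zhai \cite{Zhai} did so for all reversible chains, using a stochastic domination found earlier by Lupu \cite{Lupu}. The lower bounds in \cite{DLP,Ding,Zhai} all rest on the generalized second Ray--Knight theorem, whose Gaussian form requires reversibility.

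Without reversibility, the chaining results we know of are upper bounds. Lehec \cite{Lehec} proved $\tcov\lesssim\Gamma^2$ for general chains. He also gave an elementary lower bound for reversible chains, which falls slightly short of the one in \cite{DLP}. Q.~Ding and Anantharam \cite{DA} used non-reversible isomorphism theorems to bound the cover time from above in terms of the symmetrized chain. Our contribution to Theorems~\ref{thm:blanket}--\ref{thm:sector} is thus the lower bounds on blanket and cover times, together with the role of circuits.

Necessary and sufficient conditions for the continuity of local times were found by Barlow and Hawkes for L\'evy processes (see \cite{Barlow}), and by Marcus and Rosen \cite{MR} for strongly symmetric processes.

\subsection{Preliminaries}

The letters $c,C$ denote positive universal constants. Diameters refer to $\kappa$ unless another metric is named. A set is {\em $r$-separated} if $\kappa(x,y)\ge r>0$ for any two distinct points in it. The definition of $\gamma_2$ gives
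\begin{equation}\label{eq:sudakov}
r\log|S|\lesssim\Gamma(B)^2\qquad\text{for every $r$-separated }S\subseteq B,
\end{equation}
since two points of $S$ share a cell of $A_k$ as long as $|A_k|<|S|$.

\medskip\noindent{\bf Occupation identities.}
Let $h_x=H(\cdot,x)$. First-step analysis and $\pi Q=0$ give
\begin{equation}\label{eq:poisson}
Qh_x=\1_{\{x\}}/\pi(x)-1.
\end{equation}
Hence $h_x(X_t)+t-L^x_t$ is a martingale. If $\theta$ is an integrable stopping time with $X_\theta=X_0=o$, then
\begin{equation}\label{eq:occ}
\E_oL^x_\theta=\E_o\theta\qquad\text{for all }x\in V.
\end{equation}
Applied to a round trip between $x$ and $y$, this gives $\E_xL^z_{T_y}\le\kappa(x,y)$ for all $z$, with equality for $z=x$. By the Markov property, $L^x_{T_y}$ is therefore exponential with mean $\kappa(x,y)$ under $\P_x$.

\medskip\noindent{\bf Covering to a given depth.}
For $a\ge0$ and $o\in B\subseteq V$, define
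\[
\tau^a(B)=\inf\{t:L_t^x>a\text{ for all }x\in B\},\qquad
\Phi^a_o(B)=\E_oL^o_{\tau^a(B)},\qquad\Phi^a(B)=\max_{o\in B}\Phi_o^a(B).
\]
By \eqref{eq:occ}, $\Phi_o^a(B)$ is also the mean under $\P_o$ of the first time $t\ge\tau^a(B)$ with $X_t=o$. Thus $\Phi^0(B)=\tret(B)$ and $\tcov\le\Phi^0(V)\le2\tcov$. The functional $\Phi^a$ is increasing in $B$, and
\begin{equation}\label{eq:base}
\kappa(o,o')\le\Phi^a_{o'}(B)\le\Phi^a_o(B)+\kappa(o,o')\qquad(o,o'\in B).
\end{equation}

\noindent{\bf Traces.}
The {\em trace} on $S\subseteq V$ is the chain obtained by running $X$ on the clock $|S|^{-1}\sum_{x\in S}L_t^x$. Since $L_t^x/t\to1$, its stationary distribution is uniform, and so its local times are those of $X$. In particular, passing to the trace preserves $\kappa$ on $S$, as well as $\Phi^a_o(S)$.

\subsection{Outline}

Here is the full form of our result. When $Q=P-I$, let $\tbl^{\mathrm{disc}}(\delta)$ be the strong blanket time of the discrete-time chain, defined with numbers of visits in place of occupation times.

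\begin{theorem}\label{thm:main}
Consider any finite irreducible chain. Let $0<\delta<1$, $a>0$, and $W\subseteq V$ with $|W|\ge2$.
\begin{enumerate}
\item[(i)] $\tbl^\star(\delta)\lesssim\Gamma^2/(1-\delta)^2$. If $Q=P-I$, the same bound holds for $\tbl^{\mathrm{disc}}(\delta)$.
\item[(ii)] $\Phi^a(W)\gtrsim\Gamma(W)^2/\log(e+\Gamma(W)^2/a)$.
\item[(iii)] $\tbl^\circ(\delta)\gtrsim\Gamma^2/\log(2/\delta)$.
\item[(iv)] $\Phi^0(W)\gtrsim\Gamma(W)^2/\log\omega$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:blanket} follows from (i) and (iii). Theorem~\ref{thm:cover} follows from (i), (iv), and one observation: if $B$ is a circuit of size $\omega$ with least commute time $r$, then $\tret(B)\le2r$, while $\Gamma(B)^2\gtrsim r\log\omega$ by \eqref{eq:sudakov}. For reversible chains, (i) and (iv) give the main theorem of \cite{DLP} (Theorem~1.9 there).

Our plan is to imitate Talagrand's proof of the majorizing measures theorem \cite{T96}, with $\sqrt{\Phi^a(B)}$ in the role of $\E\max_{x\in B}\eta_x$. That proof needs Gaussian concentration and Sudakov minoration, and Section~\ref{sec:local} supplies a substitute for each. Section~\ref{sec:mm} combines them to show that a lower bound on $\Phi^a$ for separated sets implies a lower bound in terms of $\gamma_2$. When $a>0$, the randomness of the holding times gives the bound for separated sets. When $a=0$ the holding times are irrelevant, and Section~\ref{sec:cover} shows instead that a separated set which is covered quickly contains a large circuit.

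\section{Local times}\label{sec:local}

\subsection{The upper bound}

The chaining argument below is standard. The truncation of the local times is as in \cite[\S3]{EK}, and the passage to discrete time follows \cite[\S2.1]{DLP}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Fix a starting state and $t>0$, and let $Z_x$ be the function $s\mapsto L^x_s\wedge2t$. For $x\ne y$, write $\kappa=\kappa(x,y)$ and let $U_s$ be the value of $L^y$ when $L^x$ first exceeds $s$. Then $U_0$ is dominated by an exponential variable of mean $\kappa$. The process $U_s-U_0$ is independent of $U_0$ and is compound Poisson, with rate $1/\kappa$ and exponential jumps of mean $\kappa$. For $0<u\le2t$, Doob's inequality with $\lambda=u/(8t\kappa)\le1/(4\kappa)$ gives
\[
\P\big(\sup(Z_y-Z_x)>u\big)\le\P\Big(\sup_{s\le2t}(U_s-s)>u\Big)
\le\frac{e^{-\lambda u}}{1-\lambda\kappa}\exp\Big(\frac{2t\lambda^2\kappa}{1-\lambda\kappa}\Big)
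\le\tfrac43e^{-u^2/(12t\kappa)}.
\]
Hence $\P(\|Z_x-Z_y\|_\infty>u)\le3e^{-u^2/(12t\kappa)}$ for all $u>0$.

Take nearly optimal partitions $A_k$ for $\Gamma$, and a representative in each cell. For $k\ge1$, link the representative of each cell of $A_k$ to that of its parent. Apply the last bound to each link with $u=v2^{k/2}\sqrt{12t\kappa}$, where $v\ge2$. The total failure probability is at most $\sum_{k\ge1}3\cdot2^{2^k}e^{-v^22^k}\le Ce^{-v^2}$. When no link fails, $\max_{x,y}\|Z_x-Z_y\|_\infty\le Cv\sqrt t\,\Gamma$. Put $\e=(1-\delta)/4$. Since $\min_xL^x_t\le t\le\max_xL^x_t$, we obtain
\begin{equation}\label{eq:uniform}
\P\Big(\max_x|L_t^x-t|>\e t\Big)\le Ce^{-c\e^2t/\Gamma^2}.
\end{equation}
The left side bounds $\P(\tau^\star(\delta)>t)$, and integrating over $t$ proves the first claim.

If $Q=P-I$, the number of steps of $P$ taken from $x$ by time $t$ is $\Pi_x(\pi(x)L^x_t)$, where $\Pi_x$ is a unit Poisson process. Off the event in \eqref{eq:uniform} and a further event of probability $2e^{-c\e^2\pi(x)t}$, this number lies within $2\e\pi(x)t$ of $\pi(x)t$. List the states so that $\pi(x_1)\le\pi(x_2)\le\cdots$. Since $\kappa(x,y)\ge1/\pi(x)$ for $y\ne x$, \eqref{eq:sudakov} gives $\pi(x_k)\gtrsim\log(k+1)/\Gamma^2$. So for $t\ge C\Gamma^2/\e^2$ the further events have total probability at most $Ce^{-c\e^2t/\Gamma^2}$. Outside all these events, the discrete chain meets the strong blanket condition within $2t$ steps. Integrate again.
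\end{proof}

\subsection{Concentration}

As in Aldous' proof of weak concentration \cite{Aldous}, we track the expected time still needed to finish. We bound all moments of its decrements by the argument behind Garsia's energy inequality \cite{Garsia}.

\begin{lemma}\label{lem:conc}
Let $B\subseteq V$ have diameter at most $\Delta$, where $\Delta>0$. Let $w$ be a probability vector on $B$, put $A_t=\sum_{x\in B}w_xL_t^x$, and let $Y=A_{\tau^a(B)}$ with $a\ge0$. Then $|\E_zY-\E_{z'}Y|\le\Delta$ for all $z,z'\in V$. Moreover, with $\mu=\E_zY$, for all $v>0$,
\[
\P_z(|Y-\mu|\ge v)\le2\exp\Big(-\frac{v^2}{50\Delta(\mu+v+\Delta)}\Big).
\]
\end{lemma}

\begin{proof}
For $\ell\in[0,\infty)^V$, let $\tau(\ell)=\inf\{t\ge0:\ell_x+L_t^x>a\text{ for all }x\in B\}$, and put
\[
f(u,\ell)=\E_uA_{\tau(\ell)},\qquad F(\ell)=\max_{u\in V}f(u,\ell).
\]
For $u,u'\in B$, waiting until $T_{u'}$ gives $f(u,\ell)\le\E_uA_{T_{u'}}+f(u',\ell)\le\Delta+f(u',\ell)$. For $u\notin B$, $f(u,\ell)$ is an average of the values on $B$. Therefore
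\begin{equation}\label{eq:osc}
0\le F(\ell)-f(u,\ell)\le\Delta\qquad\text{for all }u\in V,
\end{equation}
and $\ell=0$ gives the first claim. If $\ell^{(n)}\uparrow\ell$, then $\tau(\ell^{(n)})\downarrow\tau(\ell)$ by right-continuity of inverse local times. So $t\mapsto F(L_t)$ is nonincreasing and left-continuous.

For a finite stopping time $\rho$, the strong Markov property gives
\begin{equation}\label{eq:remaining}
f(X_\rho,L_\rho)=\E[(Y-A_\rho)^+\mid\F_\rho].
\end{equation}
Let $\sigma_k=\inf\{t:A_t\ge k\Delta\}$. By \eqref{eq:osc} and \eqref{eq:remaining}, every stopping time $\rho\in[\sigma_k,\sigma_{k+1}]$ satisfies
\begin{equation}\label{eq:potential}
\E[F(L_\rho)-F(L_{\sigma_{k+1}})\mid\F_\rho]\le2\Delta.
\end{equation}

Fix $k$, condition on $\F_{\sigma_k}$, and put $\xi=F(L_{\sigma_k})-F(L_{\sigma_{k+1}})\ge0$. For $s\ge0$, take
\[
\rho=\sigma_{k+1}\wedge\inf\{t\ge\sigma_k:F(L_t)<F(L_{\sigma_k})-s\}.
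\]
By left-continuity, $F(L_\rho)\ge F(L_{\sigma_k})-s$ and $\{\xi>s\}=\{\rho<\sigma_{k+1}\}\in\F_\rho$. Hence \eqref{eq:potential} yields
\[
\E(\xi-s)^+\le2\Delta\,\P(\xi>s).
\]
Multiplying by $p(p-1)s^{p-2}$ and integrating gives $\E\xi^p\le2\Delta p\,\E\xi^{p-1}$ for integers $p\ge2$. Also $\E\xi\le2\Delta$, so $\E\xi^p\le p!\,(2\Delta)^p$.

Now consider the martingale $M_k=\E[Y\mid\F_{\sigma_k}]=(Y\wedge k\Delta)+f(X_{\sigma_k},L_{\sigma_k})$. By \eqref{eq:osc}, $|M_{k+1}-M_k|\le2\Delta+\xi$, and so
\[
\E\big[|M_{k+1}-M_k|^p\mid\F_{\sigma_k}\big]\le e\,p!\,(2\Delta)^p\le\tfrac{p!}2\cdot22\Delta^2\cdot(2\Delta)^{p-2}\qquad(p\ge2).
\]
Bernstein's inequality for martingales gives $\P(|M_k-\mu|\ge v)\le2\exp(-v^2/(44k\Delta^2+4\Delta v))$. Take $k=\lceil(\mu+v)/\Delta\rceil$. If $Y<k\Delta$ then $M_k=Y$, and otherwise $M_k\ge k\Delta\ge\mu+v$. Thus $|Y-\mu|\ge v$ implies $|M_k-\mu|\ge v$, and the lemma follows.
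\end{proof}

Theorem~\ref{thm:conc} follows by taking $B=V$, $w=\pi$, $a=0$, and $\Delta=2\thit$.

\subsection{Geometry of the commute metric}\label{sec:geometry}

For $u\ne v$ put $c_{uv}=\pi(u)Q(u,v)$, and let $c_u=\sum_{v\ne u}c_{uv}=\sum_{v\ne u}c_{vu}$. Thus $c_u$ is the rate of leaving $u$ per unit of local time at $u$, and $\En(f)=\frac12\sum_{u\ne v}c_{uv}(f(u)-f(v))^2$. By \eqref{eq:poisson},
\begin{equation}\label{eq:energy}
\langle f,Q(h_x-h_y)\rangle_\pi=f(x)-f(y),\qquad\text{so}\qquad\En(h_x-h_y)=\kappa(x,y).
\end{equation}
With independent standard Gaussians $g_{uv}$, the process $\eta_x=\sum_{u\ne v}\sqrt{c_{uv}/2}\,(h_x(u)-h_x(v))g_{uv}$ therefore has $\E(\eta_x-\eta_y)^2=\kappa(x,y)$.

The commute time $\kappa^s$ of the symmetrized chain is the effective resistance for the conductances $(c_{uv}+c_{vu})/2$. The Dirichlet principle, tested with $f=h_x-h_y$, gives
\begin{equation}\label{eq:dirichlet}
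\kappa^s(x,y)=\sup_f\frac{(f(x)-f(y))^2}{\En(f)}\ge\kappa(x,y).
\end{equation}
These facts are known; see Doyle and Steiner \cite{DS}. Foster's theorem \cite{Foster}, which is also used in \cite{DLP}, states that $\sum_{u\ne v}c_{uv}\kappa^s(u,v)=2(|V|-1)$. Consequently,
\begin{equation}\label{eq:foster}
\text{if $V$ is $r$-separated, then at least half of the states have }c_u\le4/r.
\end{equation}

\subsection{A Poisson minoration}

The next lemma extracts independent random variables from an arbitrary separated set. Its representation of the holding times by Poisson clocks is classical, and was recently applied to multiple cover times by Holmes and Peres \cite{HP}.

\begin{lemma}\label{lem:minor}
Let $S$ be $r$-separated with $|S|\ge2$, let $o\in S$ and $b>0$, and put $k=\lceil|S|/2\rceil$. If $N_1,\dots,N_k$ are independent Poisson variables of mean $4b/r$, then
\[
\Phi_o^b(S)\ge\frac r4\,\E\max_{i\le k}N_i.
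\]
\end{lemma}

\begin{proof}
Passing to the trace, assume that $S=V$. Build the chain from its jump chain $\hat X$, started at $o$, and independent Poisson processes $\Pi_u$ of rates $c_u$. The chain leaves $u$ each time $L^u$ reaches a point of $\Pi_u$. Let $\theta$ be the first time $t\ge\tau^b(S)$ with $X_t=o$, and let $J_u=\Pi_u(L^u_\theta)$ be the number of jumps out of $u$ by then. Clearly $J_u\ge\Pi_u(b)$.

Condition on all the clocks $\Pi$. The total number of jumps by time $\theta$ is then an integrable stopping time for $\hat X$: it is the first step at which $\hat X$ is at $o$ and has visited each $u$ at least $\Pi_u(b)+1$ times. Since $\hat X$ ends where it began, $u\mapsto\E[J_u\mid\Pi]$ is an invariant measure for $\hat X$. It is therefore proportional to $u\mapsto c_u$. It follows that
\[
\frac{\E[J_o\mid\Pi]}{c_o}=\max_u\frac{\E[J_u\mid\Pi]}{c_u}\ge\max_u\frac{\Pi_u(b)}{c_u}.
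\]
By optional stopping, $\E J_o=c_o\E L^o_\theta=c_o\Phi_o^b(S)$. Hence $\Phi_o^b(S)\ge\E\max_u\Pi_u(b)/c_u$.

By \eqref{eq:foster}, there are $k$ states with $c_u\le4/r$. For the $i$th of them, realize $\Pi_u(b)$ by thinning $N_i$ with retention probability $rc_u/4$. Then $\E[\Pi_u(b)/c_u\mid N_1,\dots,N_k]=rN_i/4$, and Jensen's inequality finishes the proof.
\end{proof}

\begin{cor}\label{cor:minor}
In the setting of Lemma~\ref{lem:minor},
\begin{align}
\Phi_o^b(S)&\ge b+\tfrac14\sqrt{br\log k}&&\text{if }16\le\log k\le4b/r,\label{eq:gaussregime}\\
\Phi_o^b(S)&\ge\frac{r\log|S|}{8\log(e+b^{-1}r\log|S|)}-r&&\text{in all cases.}\label{eq:poissonregime}
\end{align}
\end{cor}

\begin{proof}
Put $\lambda=4b/r$. For \eqref{eq:gaussregime}, let $s=\sqrt{\log k}\in[4,\sqrt\lambda]$. The bound $j!\le e\sqrt j(j/e)^j$ gives $\P(N_1=j)\ge(e\sqrt j)^{-1}e^{-(j-\lambda)^2/(2\lambda)}$ for $j\ge\lambda$. The interval $[\lambda+s\sqrt\lambda,\lambda+(s+1)\sqrt\lambda]$ contains at least $\sqrt\lambda/2$ integers, each at most $3\lambda$. So
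\[
\P(N_1\ge\lambda+s\sqrt\lambda)\ge\tfrac1{10}e^{-(s+1)^2/2}\ge e^{-s^2}=1/k.
\]
Since $\E(\lambda-N_1)^+\le\sqrt\lambda/2$, we get $\E\max_iN_i-\lambda\ge(1-e^{-1})s\sqrt\lambda-\sqrt\lambda/2\ge s\sqrt\lambda/2$.

For \eqref{eq:poissonregime}, let $q=\log(e+b^{-1}r\log|S|)$ and $j=\lfloor(\log k)/q\rfloor\ge(\log|S|)/q-2$. If $j\ge1$, splitting $N_1$ into $j$ independent Poisson variables gives
\[
\P(N_1\ge j)\ge(1-e^{-\lambda/j})^j\ge(1+j/\lambda)^{-j}\ge e^{-jq}\ge1/k.
\]
Hence $\E\max_iN_i\ge j/2$, which also holds if $j=0$.
\end{proof}

\section{Majorizing measures}\label{sec:mm}

We use the following theorem of Talagrand \cite[Prop.~4.3]{T96}, in the form recorded in \cite[Thm.~3.3]{DLP}. The dependence on $\beta$ follows by scaling. Here $B_d(x,s)$ denotes a closed ball.

\begin{theorem}\label{thm:talagrand}
There is $\rho_0\ge2$ with the following property. Let $(T,d)$ be a finite metric space, $\rho\ge\rho_0$, and $\beta>0$. Let $\varphi_j:T\to[0,\infty)$, $j\in\mathbb Z$, be nondecreasing in $j$. Suppose that whenever $x_1,\dots,x_m\in B_d(x,\rho^j)$ have mutual distances at least $\rho^{j-1}$,
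\begin{equation}\label{eq:growthcond}
\varphi_j(x)\ge\beta\rho^j\sqrt{\log m}+\min_i\varphi_{j-2}(x_i).
\end{equation}
Then $\beta\,\gamma_2(T,d)\lesssim_\rho\sup_{x,j}\varphi_j(x)$.
\end{theorem}

From now on, fix the universal constants $\rho=\max(\rho_0,4000)$ and $K_0=16\rho^2$.

\subsection{A growth inequality}

Consider many small clusters that lie far apart. By concentration, no cluster is covered until its center has received nearly the expected amount of local time. By the Poisson minoration, some center receives that amount late.

\begin{lemma}\label{lem:growth}
Let $a\ge0$ and let $B$ have diameter at most $R$. Let $B_1,\dots,B_{2k}\subseteq B$ have diameters at most $10^{-6}r$, and let $x_i\in B_i$ satisfy $\kappa(x_i,x_j)\ge r$ for $i\ne j$. If $\log k\ge16$ and $\min_i\Phi^a(B_i)\ge\phi\ge r\log k$, then
\[
\sqrt{\Phi^a(B)}\ge\sqrt\phi+\tfrac1{20}\sqrt{r\log k}-\sqrt R.
\]
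\end{lemma}

\begin{proof}
Start the chain at $o=x_1$. Put $\Delta=10^{-6}r$, $Y_i=L^{x_i}_{\tau^a(B_i)}$, and $\mu_i=\E_oY_i$. We apply Lemma~\ref{lem:conc} to $B_i$, with all the weight on $x_i$. Its first assertion and \eqref{eq:base} give $\mu_i\ge\phi-2\Delta$. For $4\Delta\le v\le\phi$, the number $v'=\mu_i-\phi+v$ satisfies $v'\ge v/2$ and $\mu_i+v'+\Delta\le\phi+2v'$. Since $v'^2/(\phi+2v')\ge v^2/(8\phi)$, the second assertion gives
\[
\P_o(Y_i\le\phi-v)\le2\exp\big(-2500\,v^2/(r\phi)\big).
\]
This is trivially true for $v>\phi$ as well.

Let $g=\sqrt{\phi r\log k}$, so that $r\log k\le g\le\phi$, and let $b=\phi-g/20$. Taking $v=g/20+s$ shows that $\P_o(Y_i\le b-s)\le2k^{-2}e^{-s^2/(r\phi)}$ for all $s\ge0$. Therefore
\begin{equation}\label{eq:repair}
\sum_{i=1}^{2k}\E_o\big[(R+b-Y_i)\1_{\{Y_i\le b\}}\big]\le\frac4k\big(R+\sqrt{r\phi}\big)\le R+\frac g{100}.
\end{equation}

We can cover $S=\{x_1,\dots,x_{2k}\}$ to depth $b$ and return to $o$ as follows. First run until $\tau^a(B)$ and return to $o$. At this point $L^{x_i}\ge Y_i$ for all $i$. Then, for each $i$ with $Y_i\le b$, wait until the chain hits $x_i$, gains $b-Y_i$ more local time there, and returns to $o$. By \eqref{eq:occ}, the mean duration of such a trip equals its mean local time at $x_i$, which is $b-Y_i+\kappa(x_i,o)\le b-Y_i+R$. Hence \eqref{eq:repair} gives
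\[
\Phi_o^b(S)\le\Phi^a(B)+R+g/100.
\]
On the other hand, $b\ge0.95\phi$, so \eqref{eq:gaussregime} applies and gives $\Phi_o^b(S)\ge b+0.24g$. Together,
\[
\Phi^a(B)+R\ge\phi+0.18g\ge\Big(\sqrt\phi+\tfrac1{20}\sqrt{r\log k}\Big)^2.\qedhere
\]
\end{proof}

\subsection{From one scale to all scales}

\begin{prop}\label{prop:scales}
Let $W\subseteq V$ with $|W|\ge2$, and let $a\ge0$ and $0<\alpha\le1$. Suppose that for every $r>0$ and every $r$-separated $S\subseteq W$ with $|S|\ge2$ and diameter at most $K_0r$,
\begin{equation}\label{eq:onescale}
\Phi^a(S)\ge\alpha r\log|S|-r.
\end{equation}
Then $\Phi^a(W)\gtrsim\alpha\,\Gamma(W)^2$.
\end{prop}

\begin{proof}
Work in the space $(W,d)$ with $d=\sqrt\kappa$. Let $D=\diam_d(W)$, and define
\[
\varphi_j(x)=\sqrt{\Phi^a(B_d(x,2\rho^j))}+16\min(\rho^j,\rho D).
\]
These functions are nondecreasing in $j$. By \eqref{eq:base}, $D^2\le\Phi^a(W)$, so $\sup_{x,j}\varphi_j(x)\lesssim\sqrt{\Phi^a(W)}$. It suffices to verify \eqref{eq:growthcond} with $\beta=\sqrt\alpha/(40\rho)$.

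Take $x,x_1,\dots,x_m$ as in Theorem~\ref{thm:talagrand}. Put $B=B_d(x,2\rho^j)$ and $B_i=B_d(x_i,2\rho^{j-2})\subseteq B$. The case $m=1$ follows from monotonicity, so assume that $m\ge2$. Then $\rho^j\le\rho D$. Let $r=\rho^{2j-2}$ and $R=K_0r=16\rho^{2j}$. In the metric $\kappa$, the $x_i$ are $r$-separated, $B$ has diameter at most $R$, and each $B_i$ has diameter at most $16r/\rho^2\le10^{-6}r$. With $\phi=\min_i\Phi^a(B_i)$ and $y=\frac14\alpha\log m$, we claim that
\begin{equation}\label{eq:claim}
\sqrt{\Phi^a(B)}\ge\sqrt\phi+\tfrac1{20}\sqrt{ry}-2\sqrt R.
\end{equation}
There are three cases.
\begin{itemize}
\item If $y\le17$, the claim follows from $\Phi^a(B)\ge\phi$.
\item If $\phi\le ry$, then \eqref{eq:onescale} gives $\sqrt{\Phi^a(B)}\ge2\sqrt{ry}-\sqrt r\ge\sqrt\phi+\sqrt{ry}-\sqrt r$.
\item Otherwise, let $k=\lfloor e^y\rfloor$. Then $2k\le m$ and $16\le y-1\le\log k\le\phi/r$. Apply Lemma~\ref{lem:growth} to $2k$ of the sets $B_i$, and use $\sqrt{y-1}\ge\sqrt y-1$.
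\end{itemize}
Finally, $\frac1{20}\sqrt{ry}=\beta\rho^j\sqrt{\log m}$ and $16\rho^j-16\rho^{j-2}\ge2\sqrt R$. So \eqref{eq:claim} implies \eqref{eq:growthcond}.
\end{proof}

\subsection{The blanket time}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By \eqref{eq:poissonregime} and \eqref{eq:sudakov}, hypothesis \eqref{eq:onescale} holds with $\alpha=c/\log(e+\Gamma(W)^2/a)$. Apply Proposition~\ref{prop:scales}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $\Delta$ be the diameter of $V$. We first note that for all $z\in V$ and $a,t>0$,
\begin{equation}\label{eq:early}
\P_z(\tau^a(V)\le t)\lesssim\frac{t+\Delta}{\Phi^a(V)}.
\end{equation}
Indeed, we may assume that $\Phi^a(V)\ge8(t+\Delta)$. Use Lemma~\ref{lem:conc} with $w=\pi$. The mean $\mu=\E_z\tau^a(V)$ is at least $\Phi^a(V)-2\Delta\ge\frac34\Phi^a(V)$, and so $\P_z(\tau^a(V)\le t)\le\P_z(\tau^a(V)\le\mu/2)\le2e^{-c\mu/\Delta}\lesssim\Delta/\mu$.

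Some state $z$ has $\P_z(\tau_{\mathrm{cov}}>\Delta/5)>1/2$. Otherwise, repeated attempts would give $\tcov\le2\Delta/5$, whereas $\tcov\ge\thit\ge\Delta/2$. So $T=\tau^\circ(\delta)$ satisfies $\P_z(T>\Delta/5)>1/2$.

Let $t_*=c_0\Gamma^2/\log(2/\delta)$ for a small constant $c_0$, and let $t_j=2^{-j}t_*$. If $t_j<T\le2t_j$, then all local times exceed $\delta t_j$ at time $T$, so $\tau^{\delta t_j}(V)\le2t_j$. Sum over those $j\ge1$ with $2t_j>\Delta/5$, using \eqref{eq:early} and part (ii):
\[
\P_z(\Delta/5<T\le t_*)\lesssim\sum_{j\ge1}\frac{t_j}{\Gamma^2}\log\Big(e+\frac{\Gamma^2}{\delta t_j}\Big)
\lesssim\frac{t_*}{\Gamma^2}\log\Big(e+\frac{\Gamma^2}{\delta t_*}\Big)\lesssim c_0\log\frac1{c_0}.
\]
For a small universal $c_0$, the left side is at most $1/4$. Then $\P_z(T>t_*)\ge1/4$, and $\tbl^\circ(\delta)\ge t_*/4$.
\end{proof}

\begin{remark}
The factor $\log(2/\delta)$ is optimal. On the directed $n$-cycle, $N$ laps are complete by time $2nN$, except with probability $e^{-cnN}$. The first $N$ holding times at a given state sum to less than $2\delta N$ with probability at most $(2e\delta)^N$. A union bound gives $\tbl^\circ(\delta)\lesssim n\log n/\log(1/\delta)$ for $1/n\le\delta\le1/20$. The same example shows that (iii) needs continuous time, since the discrete rotation blankets the cycle in one lap.
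\end{remark}

\section{The cover time}\label{sec:cover}

To prove Theorem~\ref{thm:main}(iv), it remains to establish \eqref{eq:onescale} for $a=0$ with $\alpha\asymp1/\log\omega$.

\subsection{Finding a circuit}

A separated set can be covered much faster than its commute times only if the order of the visits is nearly deterministic.

\begin{lemma}\label{lem:order}
Let $U$ be $r$-separated, with $|U|=j\ge2$ and diameter at most $R$. If $\E_z\tau^0(U)\le r/4$ for some $z\in V$, then $U$ has an ordering $x_1,\dots,x_j$ with $\sum_{i<j}H(x_i,x_{i+1})\le2R$.
\end{lemma}

\begin{proof}
Call an ordering of $U$ {\em good} if $H(x,y)<r/2$ whenever $x$ precedes $y$. Since $U$ is $r$-separated, at most one ordering is good. Let $\theta$ be the first time at which the chain is at some $x\in U$ while some unvisited $y\in U$ has $H(x,y)\ge r/2$. The strong Markov property gives $\E_z\tau^0(U)\ge\frac r2\P_z(\theta<\infty)$, so $\P_z(\theta=\infty)\ge1/2$. When $\theta=\infty$, the order of first visits is good. Hence a good ordering $x_1,\dots,x_j$ exists, and the chain follows it with probability at least $1/2$.

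For the chain started at $x_i$, let $e_i$ be the mean hitting time of $\{x_{i+1},\dots,x_j\}$. Let $q_i$ be the probability that this set is entered at a point other than $x_{i+1}$. The strong Markov property at the successive first visits gives
\[
\prod_{i<j}(1-q_i)\ge\frac12\qquad\text{and}\qquad\frac12\sum_{i<j}e_i\le\E_z\tau^0(U)\le\frac r4.
\]
Since $H(x_i,x_{i+1})\le e_i+q_iR$, the sum in question is at most $r/2+R\log2\le2R$.
\end{proof}

The next lemma passes to a subsequence on which all the backward hitting times are nearly equal.

\begin{lemma}\label{lem:extract}
For $K\ge1$ and $0<\e<1/2$ there is an integer $n=n(K,\e)$ with the following property. Let $k\ge2$, and let $x_0,\dots,x_{k^n}$ satisfy $r\le\kappa(x_i,x_l)\le Kr$ for $i\ne l$ and $\sum_{i<k^n}H(x_i,x_{i+1})\le2Kr$. Then there are a subsequence $y_0,\dots,y_k$ and a number $g>0$ such that
\begin{equation}\label{eq:extract}
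\sum_{i<k}H(y_i,y_{i+1})\le\e g,\qquad(1-2\e)g\le H(y_l,y_i)\le g\quad\text{for all }i<l.
\end{equation}
For $\e=1/5$, the set $\{y_0,\dots,y_k\}$ is a circuit.
\end{lemma}

\begin{proof}
For an interval $I=[p,q]$ with integer endpoints $p<q$, put
\[
\ell(I)=\sum_{p\le i<q}H(x_i,x_{i+1}),\qquad g(I)=\ell(I)+H(x_q,x_p).
\]
The triangle inequality for $H$ shows that $g$ is increasing under inclusion and that $r\le g(I)\le3Kr$. The {\em pieces} of $I$ are the $k$ consecutive intervals of equal length into which it divides. Let $n=n_1+n_2$, where $n_1=\lceil\log_2(2K/\e)\rceil$ and $n_2=\lceil\e^{-1}\log(3K)\rceil$.

Start from $[0,k^n]$ and pass $n_1$ times to the piece with the least $\ell$. This reaches an interval with $\ell(I)\le\e r$. Next, as long as the current interval $I$ has a piece $I'$ with $g(I')<(1-\e)g(I)$, pass to that piece. This happens fewer than $n_2$ times, since $g\ge r$. We stop at an interval $I$ of length at least $k$, all of whose pieces have $g(I')\ge(1-\e)g(I)$.

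Let $g=g(I)$, and let $y_0,\dots,y_k$ be the states at the endpoints of the pieces. The first bound in \eqref{eq:extract} follows from $\ell(I)\le\e r\le\e g$. For $i<l$, the interval $J$ from $y_i$ to $y_l$ lies in $I$ and contains a piece. So $H(y_l,y_i)=g(J)-\ell(J)\in[(1-2\e)g,g]$. When $\e=1/5$, the tour through $y_0,\dots,y_k$ costs at most $6g/5$ and all commute times are at least $3g/5$, which gives \eqref{eq:circuit}.
\end{proof}

\subsection{A Matthews bound in blocks}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
Let $S$ be $r$-separated with diameter at most $K_0r$, and put $j=\omega^{n(K_0,1/5)}+1$. Then
\begin{equation}\label{eq:block}
\E_z\tau^0(U)>r/4\qquad\text{for all }z\in V\text{ and all }U\subseteq S\text{ with }|U|=j.
\end{equation}
Otherwise Lemma~\ref{lem:order}, followed by Lemma~\ref{lem:extract} with $k=\omega$, would produce a circuit of size $\omega+1$.

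We now use Matthews' random ordering \cite{Matthews}. Order $S$ uniformly at random, independently of the chain. Let $N=\lfloor\log|S|/\log(2j)\rfloor$, and for $0\le i\le N$ let $S_i$ consist of the first $(2j)^i$ points. Given the trajectory and $S_{i+1}$, the set $S_i$ is a uniformly random subset of $S_{i+1}$ of density $1/(2j)$. With probability at least $1/2$, it misses all of the $j$ points of $S_{i+1}$ that are discovered last. So with probability at least $1/2$, at least $j$ points of $S_{i+1}$ are unvisited at time $\tau^0(S_i)$.

Condition on the ordering and on the trajectory up to that time. By \eqref{eq:block} and the strong Markov property, $\E[\tau^0(S_{i+1})-\tau^0(S_i)]\ge r/8$. Summing over $i<N$,
\[
\Phi^0(S)\ge\frac{rN}8\ge\frac{r\log|S|}{8\log(2j)}-r.
\]
Since $K_0$ is universal and $\omega\ge2$, we have $\log(2j)\lesssim\log\omega$. Proposition~\ref{prop:scales} completes the proof.
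\end{proof}

\subsection{Additional applications}

\begin{proof}[Proof of Theorem~\ref{thm:sector}]
By \eqref{eq:energy} and the sector condition, $(f(x)-f(y))^2\le\Lambda^2\En(f)\kappa(x,y)$. With \eqref{eq:dirichlet}, this gives $\kappa\le\kappa^s\le\Lambda^2\kappa$. In view of Theorem~\ref{thm:cover}, it suffices to bound $\omega$ in terms of $\Lambda$.

Let $p=\lceil8\Lambda\rceil$, $\e=1/(64\Lambda)$, and $k=3p-1$, and suppose that $\omega>k^{n(2,\e)}$. An initial segment of a largest circuit satisfies the hypotheses of Lemma~\ref{lem:extract} with $K=2$. We obtain $y_0,\dots,y_k$ with $|H(y_l,y_i)-g\1_{\{l>i\}}|\le2\e g$ for all $i,l$. For a vector $\mu$ with sum zero, put $h_\mu=\sum_i\mu_ih_{y_i}$. For two such vectors, \eqref{eq:poisson} gives
\[
\langle h_\mu,Qh_\nu\rangle_\pi=\sum_{i,l}\mu_i\nu_lH(y_l,y_i).
\]
Let $u_1,u_2,u_3$ be the uniform distributions on the three consecutive thirds of $\{0,\dots,k\}$, and take $\mu=u_1-u_2$ and $\nu=u_2-u_3$. Then $\sum_{i<l}\mu_i\nu_l\ge1/2$, while $\sum_{i<l}\mu_i\mu_l=\sum_{i<l}\nu_i\nu_l=-1/p$. Hence
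\[
\langle h_\mu,Qh_\nu\rangle_\pi\ge\big(\tfrac12-8\e\big)g\ge\tfrac38g,\qquad
\En(h_\mu),\,\En(h_\nu)\le\big(\tfrac1p+8\e\big)g\le\frac g{4\Lambda}.
\]
This contradicts the sector condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EK}]
The ``if'' part is \cite[Thm.~1.1]{EK}. For the converse, assume that the local times are jointly $d$-continuous.

Let $S$ be a finite set of states with $|S|\ge2$. The continuous additive functional $|S|^{-1}\sum_{x\in S}L^x_t$ has fine support $S$. Changing time by its inverse gives a right-continuous strong Markov process on $S$ \cite[Ch.~V]{BG}. By recurrence and communication this is an irreducible finite chain, and it spends time $L^x/|S|$ at $x$. If $\pi_S$ is its stationary distribution, then its commute time between $x$ and $y$ is $d(x,y)^2/(|S|\pi_S(x))$. Both $d$ and the commute time are symmetric, so $\pi_S$ is uniform. Thus the finite chain has the local times of the original process and has $\kappa=d^2$, and Theorem~\ref{thm:main}(ii) applies to it.

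Fix a $d$-compact set $K$, a countable dense subset $K'$, and $a>0$. For $o\in K$, let $\zeta=\inf\{t:L^o_t>2a\}$. Then $\zeta<\infty$, $X_\zeta=o$, and $L^o_\zeta=2a$. By continuity, there is an open ball $U_o$ around $o$ such that
\[
\P_o\big(L^x_\zeta>a\text{ for all }x\in U_o\cap K'\big)\ge1/2.
\]
Let $S$ be a finite subset of $(U_o\cap K')\cup\{o\}$ containing $o$. Repeating this trial independently until it succeeds gives $\Phi^a_o(S)\le4a$, and so $\Phi^a(S)\le8a$ by \eqref{eq:base}. Theorem~\ref{thm:main}(ii) now shows that $q=\Gamma(S)^2/a$ satisfies $q\lesssim\log(e+q)$. Hence $\Gamma(S)\lesssim\sqrt a$. The majorizing measures theorem and monotone convergence give
\begin{equation}\label{eq:localosc}
\E\sup_{x,y\in U_o\cap K'}(\eta_x-\eta_y)\le C\sqrt a.
\end{equation}

Cover $K$ by finitely many of these balls, $U_1,\dots,U_N$. For $\e>0$, let
\[
Z_i(\e)=\sup\{\eta_x-\eta_y:x,y\in U_i\cap K',\ d(x,y)\le\e\}.
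\]
We have $\E Z_i(\e)\le C\sqrt a$ by \eqref{eq:localosc}, and $\operatorname{Var}Z_i(\e)\le\e^2$ by the Gaussian Poincar\'e inequality. For small $\e$, any two points of $K$ within distance $\e$ lie in a common $U_i$. Then
\[
\E\sup_{x,y\in K',\ d(x,y)\le\e}|\eta_x-\eta_y|\le\E\max_iZ_i(\e)\le C\sqrt a+N\e.
\]
Let $\e\to0$ and then $a\to0$. It follows that $\eta$ is almost surely uniformly continuous on $K'$, and so it has a continuous version on $K$.
\end{proof}

\section{Open problems and further discussion}

Theorem~\ref{thm:cover} identifies the worst ratio $\Gamma(B)^2/\tret(B)$ over the subsets of a given chain. For the whole state space it leaves a window of width $\log\omega$, and so it does not determine the order of $\tcov$ when there are large circuits. Commute times alone cannot do so. The directed cycle and the complete graph on $n$ vertices have comparable commute times, but their cover times differ by a factor of order $\log n$.

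\begin{question}
If two chains on the same state space satisfy $H(x,y)\asymp H'(x,y)$ for all $x,y$, are their cover times comparable? Can the cover time of every finite chain be approximated within a constant factor in deterministic polynomial time?
\end{question}

Our argument loses constant factors, so it does not recover the asymptotic formula $\tcov\sim\frac12(\E\max_x\eta_x)^2$, which holds for reversible chains with $\thit=o(\tcov)$ \cite{Zhai}.

\begin{question}
Under what conditions, weaker than reversibility, does this asymptotic formula hold?
\end{question}

\begin{thebibliography}{99}

\bibitem{Aldous} D.~Aldous. Threshold limits for cover times. {\em J. Theoret. Probab.}, 4:197--211, 1991.

\bibitem{AF} D.~Aldous and J.~Fill. {\em Reversible Markov Chains and Random Walks on Graphs}. Unfinished monograph.

\bibitem{Barlow} M.~T. Barlow. Necessary and sufficient conditions for the continuity of local time of L\'evy processes. {\em Ann. Probab.}, 16:1389--1427, 1988.

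\bibitem{BG} R.~M. Blumenthal and R.~K. Getoor. {\em Markov Processes and Potential Theory}. Academic Press, 1968.

\bibitem{Ding} J.~Ding. Asymptotics of cover times via Gaussian free fields: bounded-degree graphs and general trees. {\em Ann. Probab.}, 42:464--496, 2014.

\bibitem{DLP} J.~Ding, J.~R. Lee, and Y.~Peres. Cover times, blanket times, and majorizing measures. {\em Ann. of Math. (2)}, 175:1409--1471, 2012. Numbering as in arXiv:1004.4371.

\bibitem{DA} Q.~Ding and V.~Anantharam. The density formula approach for non-reversible isomorphism theorems, with applications. arXiv:2503.12859.

\bibitem{DS} P.~G. Doyle and J.~Steiner. Commuting time geometry of ergodic Markov chains. arXiv:1107.2612.

\bibitem{EK} N.~Eisenbaum and H.~Kaspi. On the continuity of local times of Borel right Markov processes. {\em Ann. Probab.}, 35:915--934, 2007.

\bibitem{Foster} R.~M. Foster. The average impedance of an electrical network. In {\em Reissner Anniversary Volume}, pages 333--340. J.~W. Edwards, 1948.

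\bibitem{Garsia} A.~M. Garsia. {\em Martingale Inequalities: Seminar Notes on Recent Progress}. Benjamin, 1973.

\bibitem{HP} M.~Holmes and Y.~Peres. Monotonicity of multiple-cover times under uniform speed-up. arXiv:2612.04666.

\bibitem{KKLV} J.~Kahn, J.~H. Kim, L.~Lov\'asz, and V.~H. Vu. The cover time, the blanket time, and the Matthews bound. In {\em Proc. 41st FOCS}, pages 467--475, 2000.

\bibitem{Lehec} J.~Lehec. Cover times and generic chaining. {\em J. Appl. Probab.}, 51, 2014. arXiv:1207.1024.

\bibitem{Lupu} T.~Lupu. From loop clusters and random interlacements to the free field. {\em Ann. Probab.}, 44:2117--2146, 2016.

\bibitem{MR} M.~B. Marcus and J.~Rosen. Sample path properties of the local times of strongly symmetric Markov processes via Gaussian processes. {\em Ann. Probab.}, 20:1603--1684, 1992.

\bibitem{Matthews} P.~Matthews. Covering problems for Markov chains. {\em Ann. Probab.}, 16:1215--1228, 1988.

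\bibitem{T87} M.~Talagrand. Regularity of Gaussian processes. {\em Acta Math.}, 159:99--149, 1987.

\bibitem{T96} M.~Talagrand. Majorizing measures: the generic chaining. {\em Ann. Probab.}, 24:1049--1103, 1996.

\bibitem{WZ} P.~Winkler and D.~Zuckerman. Multiple cover time. {\em Random Structures Algorithms}, 9:403--411, 1996.

\bibitem{Zhai} A.~Zhai. Exponential concentration of cover times. {\em Electron. J. Probab.}, 23, 2018. arXiv:1407.7617.

\end{thebibliography}

\end{document}
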